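# Non-self-dual Yang–Mills connections on every SU(2)-bundle over the four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $SU(2)$-bundle over the round $S^4$ carries smooth Yang–Mills connections of arbitrarily large energy. In particular, non-self-dual solutions with second Chern number $\pm1$ exist. This is the case left open by Sadun and Segert in 1991. The solutions concentrate along two trefoil knots, one carrying self-dual curvature and the other anti-self-dual curvature. For an infinite-dimensional family of small boundary values, the same construction gives infinitely many solutions of the Dirichlet problem on the four-ball in every relative Chern class.

## 1. Introduction

Identify $\mathfrak{su}(2)$ with $(\mathbb R^3,\times)$, so that $|u|^2=-2\operatorname{tr}u^2$. For an $SU(2)$-connection $A$ on $S^4$,
$$
\mathrm{YM}(A)=\tfrac12\|F_A\|_2^2,\qquad c_2=\frac{\|F_A^-\|_2^2-\|F_A^+\|_2^2}{16\pi^2}.
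$$
The minima of YM are the instantons, for which $F_A^+$ or $F_A^-$ vanishes. They were classified in [ADHM]. We call the other critical points *non-self-dual*. They are necessarily unstable [BL], and the question of their existence goes back to the 1970s [AJ].

**Previous results.** Sibner, Sibner and Uhlenbeck [SSU] found infinitely many non-self-dual solutions with $c_2=0$; see also Parker [Pa]. Sadun and Segert [SS] found a solution with $c_2=(n_+^2-n_-^2)/8$ for every pair of odd integers $n_\pm\ge3$; see also Bor [Bo]. This covers every $c_2\ne\pm1$, with finitely many pairs $n_\pm$ for each $c_2\neq0$. In the opposite direction, Gursky, Kelleher and Streets [GKS] proved that non-self-dual solutions have energy at least $8\pi^2(|c_2|+2)$. Yin [Yi] and Waldron and Yin [WY] found obstructions to gluing instantons to anti-instantons, and [WY] improves this energy gap. To my knowledge, existence for $c_2=\pm1$ has remained open, and no nontrivial $SU(2)$-bundle over $S^4$ was known to have infinitely many critical values.

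**Theorem 1.** *For every $\Lambda\ge1$ there are $N_0$ and $C$ with the following property. Let $k_+,k_-\ge N_0$ be integers with $\Lambda^{-1}\le k_+/k_-\le\Lambda$. Then the $SU(2)$-bundle over the round $S^4$ with $c_2=k_--k_+$ carries a smooth Yang–Mills connection with*
$$
\big|\,\|F^\pm\|_2^2-16\pi^2k_\pm\big|\le C .
$$
*Consequently every $SU(2)$-bundle over $S^4$, including those with $c_2=\pm1$, carries a sequence of non-self-dual Yang–Mills connections whose energies tend to infinity.*

These connections are irreducible, since reducible Yang–Mills connections on these bundles are flat. By conformal invariance, they give finite-action solutions on $\mathbb R^4$ of every charge.

The corresponding question on the unit ball $\mathbb B\subset\mathbb C^2$ is the Dirichlet problem: find Yang–Mills connections whose pull-back under $i:S^3\to\overline{\mathbb B}$ is gauge equivalent to a given connection. The Chern–Weil integrals of connections with a given boundary value differ by integers, which defines the relative Chern number. Marini [Ma] found an absolute minimizer. Isobe and Marini found a solution in an adjacent class [IM1]. For suitable small boundary values they found at least two or three solutions in that class [IM2]. They conjectured that multiple solutions exist in every class for a rather general family of small boundary values [IM2, Part II, Conjecture 8.1].

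Let $O(2)$ act on $S^4=\mathbb C^2\cup\{\infty\}$ by
$$
e^{\theta J}(y_1,y_2)=(e^{2i\theta}y_1,e^{3i\theta}y_2),\qquad \sigma(y)=\bar y .
$$
Call a real differential form *odd* if it is invariant under the circle and changes sign under $\sigma$.

**Theorem 2.** *Let $a_0$ be a smooth odd $1$-form on $S^3$, and let $\gamma_0$ be the closed and coclosed $2$-form on $\overline{\mathbb B}$ with $i^*\gamma_0=da_0$. Assume $2|\gamma_0^+(0)|>3|\gamma_0^-(0)|$, as holds for the standard contact form. Fix a unit vector $\mathbf e\in\mathfrak{su}(2)$. For every sufficiently small $\varepsilon>0$, the Dirichlet problem with boundary value $\varepsilon a_0\mathbf e$ has smooth solutions of arbitrarily large energy in every relative Chern class.*

This gives a strong form of the conjectured conclusion for these boundary values. Boundary values without symmetry are not treated.

**Method.** We start with an abelian solution that has Dirac monopole singularities along two orbits $K_\pm$ of the circle. We fill in $K_+$ with a self-dual BPS monopole of large mass $m_+$, and $K_-$ with an anti-self-dual one of mass $m_-$. The resulting Chern number is $m_--m_+$ plus a constant. The gluing breaks $O(2)$ to a dihedral group of order $2(m_++m_-)$. This group is large enough to leave only four approximate zero modes, which move the two knots. The problem then reduces to finding a topologically stable critical point of an explicit function.

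The two fillings are related in the same way as the two constituent monopoles of a caloron [KvB, LL], which were glued in the self-dual setting by Foscolo and Ross [FR]. Here they have opposite dualities. The order of a symmetry group is used as a large parameter for the Yamabe equation in [DMPP]. The reduction in an energy norm follows the scheme of [IM2], and the stress-energy tensor is used to derive balancing conditions in [Yi].

We work with oriented Euclidean rank-three bundles. Over $S^4$ and $\mathbb B$ these are the adjoint bundles of $SU(2)$-bundles. We use the Weitzenböck formula, for compactly supported $1$-forms $a$:
$$
\begin{aligned}
Q_A(a)&:=\|d_Aa\|_2^2+\|d_A^*a\|_2^2+\int\langle F_A,[a\wedge a]\rangle\\
&=\int|\nabla_Aa|^2+\mathrm{Ric}(a,a)+2\langle F_A,[a\wedge a]\rangle .
\end{aligned}\tag{1.1}
$$
Fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

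## 2. The model monopole

Let $W=(\mathbb R/2\pi\mathbb Z)\times\mathbb R^3$ have coordinates $(\theta,x)$, flat metric $g_0$ and orientation $d\theta\wedge dx_1\wedge dx_2\wedge dx_3$. Put $r=|x|$, $\hat x=x/r$ and $\psi=\hat x\times d\hat x$. Let $\varpi$ be the pull-back by $\hat x$ of the area form of $S^2$.

The group $O(2)$ acts on $W$ by translations in $\theta$ and by $\sigma(\theta,x)=(-\theta,Px)$, where $P=\operatorname{diag}(1,1,-1)$. We lift this action to $W\times\mathbb R^3$ by letting translations act trivially on the fibre and $\sigma$ act by $-P$.

For functions $w,h$ of $r$, the connection form
$$
-(1-w)\psi+h\,\hat x\,d\theta \tag{2.1}
$$
is $O(2)$-invariant. From $d\psi=[\psi\wedge\psi]=2\varpi\hat x$ and $\psi\times\hat x=d\hat x$ we get
$$
\begin{aligned}
F&=\big(h'\,dr\wedge d\theta-(1-w^2)\varpi\big)\hat x+w'\,dr\wedge\psi+wh\,d\hat x\wedge d\theta,\\
\langle F\wedge F\rangle&=2\big((1-w^2)h\big)'\,d\theta\wedge dr\wedge\varpi .
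\end{aligned}\tag{2.2}
$$
The curvature is self-dual if $r^2h'=1-w^2$ and $w'=-wh$. We need two solutions.

* The Dirac monopole $M^{\rm ab}$ has $w=0$ and $h=-1/r$. It preserves $\hat x$, and its curvature is $\omega_0\hat x$, where $\omega_0=r^{-2}dr\wedge d\theta-\varpi$.
* The BPS monopole $M_m$ of mass $m>0$ [PS] has $w=mr/\sinh mr$ and $h=m\coth mr-1/r$. It is smooth on $W$, and $0\le h<m$.

Apart from standard analysis, we quote one result ([Ta]; see also [AH, Chapter 3]): *at a charge-one $SU(2)$ monopole on $\mathbb R^3$, the square-integrable solutions of the linearized Bogomolny equation and the background gauge condition form a real vector space of dimension four.*

For $M=M_m$, these are the $\theta$-independent $L^2$ solutions of $d_M^-a=0$, $d_M^*a=0$. The forms $\iota_vF_M$, with $v\in\mathbb R^4$ constant, are such solutions, and $|\iota_vF_M|^2=\frac12|v|^2|F_M|^2$. They therefore make up the whole space.

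**Lemma 3.** *Let $0<\mu<1$ and $M=M_\mu$. Suppose $\nabla_Ma$ and $a/r$ lie in $L^2(W)$. Then $Q_M(a)\ge0$, with equality only if $a=\iota_vF_M$ for some $v\in\mathbb R^4$.*

*Proof.* Put $\mathcal D=d_M^*\oplus\sqrt2\,d_M^-$. Since $F_M$ is self-dual, integration by parts gives $Q_M(a)=\|\mathcal Da\|_2^2$ for compactly supported $a$. The hypotheses allow us to cut off at infinity, so this holds for the given $a$. Suppose $\mathcal Da=0$.

On the Fourier mode $e^{ik\theta}$, the operator $\mathcal D$ induces an operator $\mathcal D_k:W^{1,2}(\mathbb R^3)\to L^2(\mathbb R^3)$, which makes sense for all real $k$. On this mode,
$$
\nabla_M^*\nabla_M\ge\nabla_x^*\nabla_x+(|k|-\mu)^2\qquad(|k|>\mu),
$$
where $\nabla_x$ is the spatial covariant derivative. Self-duality gives $\mathcal D\mathcal D^*=\nabla_M^*\nabla_M$. The operator $\mathcal D^*\mathcal D$ differs from $\nabla_M^*\nabla_M$ by a bounded zeroth-order term that decays at infinity. Thus $\mathcal D_k$ is Fredholm and surjective for $|k|>\mu$, and injective for large $|k|$. By constancy of the index, it is invertible for all $|k|>\mu$.

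The nonzero Fourier modes of $a$ lie in $W^{1,2}$, because $\nabla_Ma\in L^2$ and $\mu<1$. So they vanish, and $a$ is independent of $\theta$.

It remains to show that $a\in L^2$. The part of $a$ orthogonal to $\hat x$ is in $L^2$, because $\nabla_\theta a=h\hat x\times a$. Since $\nabla_M\hat x$ decays exponentially, the real form $a^0=(1-\chi(r))\langle a,\hat x\rangle$ solves the untwisted equation $(d^*\oplus\sqrt2d^-)a^0=f$ with $f\in L^1\cap L^2(\mathbb R^3)$. The inverse symbol is locally square-integrable in dimension three, so the Fourier transform gives an $L^2$ solution of this equation. Its difference from $a^0$ is harmonic and lies in $(1+r)L^2$, and hence vanishes. The quoted result now applies. ∎

## 3. Two trefoils in equilibrium

Let $\xi(y)=Jy$ be the generator of the circle action. A *configuration* is a pair of points in the real plane $\mathbb R^2\subset\mathbb C^2$,
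$$
z_+\in(0,\infty)\times(0,\infty),\qquad z_-\in(-\infty,0)\times(0,\infty).
$$
Their orbits $K_\pm$ are free and $\sigma$-invariant. Each is a trefoil in a three-sphere about the origin. They are disjoint, because the invariant $y_1^3\bar y_2^2$ has opposite signs on them.

Let $e_1,e_2$ be the standard basis of $\mathbb R^2$, and let $\nu_\pm\in i\mathbb R^2$ be a unit vector orthogonal to $Jz_\pm$. The maps
$$
(\theta,x)\longmapsto e^{\theta J}\big(z_\pm+|Jz_\pm|(x_1e_1+x_2e_2+x_3\nu_\pm)\big)
$$
give $O(2)$-equivariant coordinates on tubes $T_\pm=\{r<r_0\}$ around $K_\pm$. We take $r_0<1/2$ so small that the closed tubes are disjoint and avoid the origin. Choose the signs of $\nu_\pm$ so that the chart **preserves orientation on $T_+$ and reverses it on $T_-$**. In either chart the round metric is a constant multiple of $g_0+O(r)$, with smooth coefficients independent of $\theta$. We put $r=r_0$ outside the tubes.

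### 3.1. The abelian fields

For $z\in\mathbb C^2$ write $z^s=e^{sJ}z$. Using the Euclidean metric, define
$$
\vartheta_z=\frac1\pi\int_{-\pi}^{\pi}\frac{\langle Jz^s,dy\rangle}{|y-z^s|^2}\,ds,\qquad
\omega_\pm=-\big(d\vartheta_{z_\pm}\pm *d\vartheta_{z_\pm}\big),
$$
$$
V(y,z)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{2\langle Jy,Jz^s\rangle+6(|y|^2-|z|^2)}{|y-z^s|^2}\,ds .
$$

**Lemma 4.** *The form $\omega_\pm$ is smooth, closed and odd on $S^4\setminus K_\pm$, and $*\omega_\pm=\pm\omega_\pm$. In $T_\pm$ it satisfies $|\nabla^j(\omega_\pm-\omega_0)|\le C_jr^{-1-j}$ for all $j\ge0$. Moreover,*
$$
\iota_\xi\omega_+=dV(\cdot,z_+),\qquad \iota_\xi\omega_-=dV(z_-,\cdot).\tag{3.1}
$$

*Proof.* Write $z=z_\pm$ and $\vartheta=\vartheta_z$. The form $\vartheta$ is odd and has harmonic coefficients. It is coclosed because the orbit is a closed curve. Hence $d{*d\vartheta}=0$, and $\omega_\pm$ is closed. Since $\omega_\pm=O(|y|^{-3})$, it is square-integrable near $\infty\in S^4$. A cutoff argument shows that it is weakly closed and coclosed across this point, so it is smooth there.

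In tube coordinates at $\theta=0$, the integrand defining $\vartheta$ is
$$
\frac{d\theta+O_1}{r^2+s^2+O_3},
$$
where $O_j$ is smooth in $(x,s)$ and vanishes to order $j$ at the origin. The denominator is comparable to $r^2+s^2$. So the integrand differs from $d\theta/(r^2+s^2)$ by a term whose $j$-th derivatives in $x$ are $O((r+|s|)^{-1-j})$. Integration gives $\nabla^j(\vartheta-d\theta/r)=O(r^{-j})$ for $j\ge1$. In this chart $\pm*=*_{g_0}+O(r)$, and the estimate for $\omega_\pm$ follows.

To prove (3.1), put $u=y-z^s$. For a vector $v$,
$$
(*d\vartheta)(\xi,v)=-\frac2\pi\int\frac{\det(Ju,u,Jz^s,v)}{|u|^4}\,ds .
$$
The form $\Omega=\langle J^{-1}\cdot,\cdot\rangle$ satisfies $\frac12\Omega\wedge\Omega=\frac16\det$. Therefore
$$
\tfrac16\det(Ju,u,Jz^s,v)=|u|^2\langle z^s,v\rangle-\langle u,Jz^s\rangle\langle J^{-1}u,v\rangle-\langle u,v\rangle\langle u,z^s\rangle .
$$
Integrate the middle term by parts, using $\partial_s|u|^{-2}=2\langle u,Jz^s\rangle|u|^{-4}$. This gives
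$$
\begin{aligned}
\frac16\int\frac{\det(Ju,u,Jz^s,v)}{|u|^4}\,ds
&=\int\Big(\frac{\langle z^s,v\rangle}{2|u|^2}-\frac{\langle u,v\rangle\langle u,z^s\rangle}{|u|^4}\Big)ds\\
&=\frac12\partial_v\!\int\frac{\langle u,z^s\rangle}{|u|^2}ds
=\frac14\partial_v\!\int\frac{|y|^2-|z|^2}{|u|^2}ds .
\end{aligned}
$$
Together with $\iota_\xi d\vartheta=-d(\vartheta(\xi))$, this proves (3.1). ∎

### 3.2. A stable critical point

The function $V(z_-,z_+)$ is invariant under simultaneous dilation of $z_+$ and $z_-$. Consider the configurations
$$
z_+=e^{-t/2}(\cos\alpha_+,\sin\alpha_+),\qquad z_-=e^{t/2}(-\cos\alpha_-,\sin\alpha_-),
$$
with $t>0$ and $0<\alpha_\pm<\pi/2$. We use coordinates $\zeta=(R,\lambda,\varphi)\in(0,1)^2\times(-\frac\pi2,\frac\pi2)$ on this set, defined by
$$
\tanh t=R\cos\varphi,\qquad \frac{\sin(\alpha_+-\alpha_-)}{\cosh t}=R\sin\varphi,\qquad
\frac{\cos(\alpha_++\alpha_-)}{\cos(\alpha_+-\alpha_-)}=2\lambda-1 .
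$$

**Proposition 5.** *There is a compact box $\mathcal P$ in these coordinates such that each of $\partial_RV$, $\partial_\lambda V$, $\partial_\varphi V$ is strictly positive on one of the two corresponding faces of $\mathcal P$ and strictly negative on the other.*

*Proof.* Put $\kappa=\sqrt{1-R^2}$ and
$$
p=\kappa\lambda=\frac{\cos\alpha_+\cos\alpha_-}{\cosh t},\qquad
q=\kappa(1-\lambda)=\frac{\sin\alpha_+\sin\alpha_-}{\cosh t}.
$$
Let $b_1=-\cos2s$, $b_2=\cos3s$ and $D=1-pb_1-qb_2$, and write $\operatorname{av}$ for the average over $s$. Then
$$
V=\operatorname{av}\frac{4pb_1+9qb_2+6R\cos\varphi}{D}.\tag{3.2}
$$
Let $f(R,\lambda)$ be its value at $\varphi=0$. The functions $b_1,b_2$ never equal $1$ simultaneously. So $f$ extends smoothly to $[0,1)\times[0,1]$, except at the corners $(0,0)$ and $(0,1)$.

*Step 1: $R$ near $1$.* Put $I_1=\operatorname{av}(pb_1/D)$ and $I_2=\operatorname{av}(qb_2/D)$. Then
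$$
f=4I_1+9I_2+6\sqrt{1-\kappa^2}\,(1+I_1+I_2).
$$
The equation $2j+3k=0$ has no nonzero integer solution with $|j|+|k|\le4$. Hence monomials in $b_1,b_2$ of degree at most four average as if the two angles were independent. This gives
$$
I_1=\tfrac12p^2+\tfrac38p^4+\tfrac34p^2q^2+O(\kappa^5),\qquad
I_2=\tfrac12q^2+\tfrac38q^4+\tfrac34p^2q^2+O(\kappa^5).
$$
We obtain the convergent Taylor expansion
$$
f=6+\tfrac12\kappa^2(5\lambda-3)^2+\kappa^4f_4(\lambda)+O(\kappa^5),
$$
$$
\kappa^4f_4=\tfrac{15}4p^4+\tfrac{75}4p^2q^2+\tfrac{45}8q^4-\tfrac32\kappa^2(p^2+q^2)-\tfrac34\kappa^4 .
$$
In particular $f_4(3/5)=9/50>0$. Thus
$$
\partial_\kappa f=\kappa(5\lambda-3)^2+4\kappa^3f_4(\lambda)+O(\kappa^4)
$$
is positive for all $\lambda\in[0,1]$ when $\kappa>0$ is small. Fix $R_2<1$ with $\partial_Rf<0$ on $\{R_2\}\times[0,1]$.

*Step 2: $\lambda$ near $0$ or $1$.* We have $\partial_\lambda f=\kappa\operatorname{av}(B/D^2)$, where
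$$
B=(4b_1-9b_2)D+(b_1-b_2)(4pb_1+9qb_2+6R).
$$
By periodicity, $b_1$ is orthogonal to every function of $b_2$, and $b_2$ is orthogonal to every function of $b_1$. Also $\operatorname{av}\big(b_j(1-\kappa b_j)^{-2}\big)=\kappa R^{-3}$. So for $0<R<1$,
$$
\partial_\lambda f(R,0)=-\kappa^2(9+6R)R^{-3}<0,\qquad
\partial_\lambda f(R,1)=\kappa^2(4+6R)R^{-3}>0 .
$$

At the corner $(0,0)$, the function $D$ vanishes where $b_2=1$. At these points $b_1\le\frac12$, so $B=9(b_1-1)<0$. Hence $B/D^2$ is uniformly bounded above for parameters near this corner. Fatou's lemma shows that $\partial_\lambda f\to-\infty$ as $(R,\lambda)\to(0,0)$.

At the corner $(0,1)$, the function $D$ vanishes where $b_1=1$. There $b_2=0$ and $B=4$, so in the same way $\partial_\lambda f\to+\infty$.

By compactness there is a small $\lambda_0>0$ such that
$$
\partial_\lambda f(R,\lambda_0)<0<\partial_\lambda f(R,1-\lambda_0)\qquad(0\le R\le R_2).
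$$

*Step 3: $R$ near $0$.* At $R=0$ we have $\partial_Rf=6\operatorname{av}D^{-1}>0$. Fix $R_1\in(0,R_2)$ with $\partial_Rf>0$ on $\{R_1\}\times[\lambda_0,1-\lambda_0]$.

*Step 4: the variable $\varphi$.* By (3.2), $\partial_\varphi V=-6R\sin\varphi\,\operatorname{av}D^{-1}$ has the sign of $-\varphi$. The strict inequalities on the sides of the rectangle persist for $|\varphi|\le\varphi_0$ if $\varphi_0$ is small. Take $\mathcal P=[R_1,R_2]\times[\lambda_0,1-\lambda_0]\times[-\varphi_0,\varphi_0]$. ∎

## 4. Approximate solutions

Fix $\mu_0>0$. Let $m_\pm$ be positive integers with
$$
N=m_++m_-,\qquad m_\pm\ge\mu_0N .
$$
Throughout, $N$ is large. Constants are independent of $m_\pm$ and of $\zeta\in\mathcal P$.

### 4.1. The abelian connection

Put $\omega=\omega_+-\omega_-$ on $U=S^4\setminus(K_+\cup K_-)$. The manifold $U$ is simply connected. Its second homology is generated by two linking spheres, on which $\omega$ has periods $\pm4\pi$. Hence $\omega$ is the curvature of an oriented plane bundle. Adding a trivial line, we obtain a bundle $E_0=\mathbb Rn\oplus n^\perp$ and a connection $A^{\rm ab}$ with parallel unit section $n$ and curvature $\omega n$. This connection is Yang–Mills.

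The action of $O(2)$ lifts to $E_0$, preserving $A^{\rm ab}$. On the fibre over the origin, let the circle act trivially and let $\sigma$ act by a half-turn reversing $n$. Since $\omega$ is odd and $U$ is simply connected, each of these maps extends uniquely to a connection-preserving lift. Uniqueness shows that the lifts form an action.

In $T_\pm\setminus K_\pm$, Lemma 4 gives
$$
\pm\omega=\omega_0+d\beta_\pm,\qquad \beta_\pm\text{ odd},\qquad |\beta_\pm|\le C|\log r|,\qquad |d\beta_\pm|\le C/r .\tag{4.1}
$$
Indeed, write the closed invariant form $\pm\omega-\omega_0$ as $\eta+d\phi\wedge d\theta$, with $\eta$ and $\phi$ defined on the punctured three-ball. Then $\eta$ is closed, $\eta=O(1/r)$ and $\phi=O(|\log r|)$. We may take $\beta_\pm=\phi\,d\theta+\int_0^1t\,\iota_x\eta(tx)\,dt$.

Let $\Theta(t)$ denote rotation through the angle $t$ about $\hat x$. After adding a constant multiple of $d\theta$ to $\beta_\pm$, there is an $O(2)$-equivariant, connection-preserving isomorphism over the punctured tube,
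$$
j_\pm:(\mathbb R^3,\;M^{\rm ab}+\beta_\pm\hat x)\longrightarrow(E_0,A^{\rm ab}),\qquad j_\pm\hat x=\pm n .
$$
To see this, note that the two plane bundles have equal curvature. We choose the constant to match their holonomies around the $\theta$-circle, and obtain a connection-preserving isomorphism. The two circle actions then differ by a character $\theta\mapsto\Theta(k\theta)$, which is removed by an integer change of the constant. Finally, the two lifts of $\sigma$ differ by a constant rotation. This is removed by composing $j_\pm$ with a rotation through half that angle.

The constant is unique, and $j_\pm$ is unique up to $\Theta(\pi)$. Since $\mathcal P$ is contractible, all these objects can be chosen to depend smoothly on $\zeta$. They do not depend on $m_\pm$.

### 4.2. Filling in the knots

Form a bundle $E\to S^4$ by gluing $T_\pm\times\mathbb R^3$ to $E_0$ with the maps $j_\pm\circ\Theta(m_\pm\theta)$. In the trivialization over $T_\pm$,
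$$
A^{\rm ab}=M^{\rm ab}+(m_\pm d\theta+\beta_\pm)\hat x .
$$
Put $\rho=N^{-1/2}$. Define a smooth connection $A$ on $E$ by $A=A^{\rm ab}$ outside the tubes and
$$
A=\chi(r/\rho)M_{m_\pm}+\big(1-\chi(r/\rho)\big)A^{\rm ab}\quad\text{in }T_\pm .
$$

Let $\tau=2\pi/N$. Translation by $\tau$ on $T_\pm\times\mathbb R^3$ corresponds on $E_0$ to the lift of $e^{\tau J}$, followed by rotation about $n$ through $\pm m_\pm\tau$. These two rotations agree, because $(m_++m_-)\tau=2\pi$. The gluing maps also commute with $\sigma$. Hence the dihedral group $\Gamma$ generated by $e^{\tau J}$ and $\sigma$ acts on $E$ and preserves $A$.

A superscript $\perp$ denotes the component orthogonal to $n$.

**Lemma 6.** *On $U$,*
$$
|A-A^{\rm ab}|\le Cr^{-1},\qquad |F_A|\le Cr^{-2},\qquad |F_A^\perp|\le Cr^{-2}e^{-cNr},\tag{4.2}
$$
*and*
$$
|F_A^\mp|\le Cr^{-1}|\log r|\quad\text{in }T_\pm.\tag{4.3}
$$
*There is an integer $k_0$, independent of $m_\pm$ and $\zeta$, such that*
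$$
c_2(E)=m_--m_++k_0,\qquad \|F_A^\pm\|_2^2=16\pi^2m_\pm+O(1).\tag{4.4}
$$

*Proof.* Work in one tube and drop the subscripts $\pm$. Put
$$
e_m=M_m-M^{\rm ab}-m\hat x\,d\theta=w\psi+m(\coth mr-1)\hat x\,d\theta .
$$
Then $|e_m|\le C/r$ and $A-A^{\rm ab}=\chi(r/\rho)(e_m-\beta\hat x)$. This gives the first bound.

For $r\le\rho$ we have $A=M_m$, and the other bounds in (4.2) follow from (2.2). Here $F_A$ is self-dual for $g_0$ and the orientation of the chart. Hence $|F_A^\mp|\le Cr|F_A|$, which gives (4.3).

For $r\ge\rho$ we have $N|e_m|+|\nabla e_m|\le CN^2e^{-mr}$. Therefore
$$
F_A=\Big(\omega_0+d\big((1-\chi(r/\rho))\beta\big)\Big)\hat x+O(N^2e^{-mr}),
$$
and the bounds follow from (4.1).

The integral of $\langle F_A\wedge F_A\rangle$ over the tube is unchanged if we alter $A$ away from its boundary. On $r\le r_0/4$, replace $A$ by a smooth connection of the form (2.1) with $w=0$ and $h=m-1/r$ near $r=r_0/4$. On $r\ge r_0/4$, use $M^{\rm ab}+\big(m\,d\theta+(1-\chi(4r/r_0))\beta\big)\hat x$. By (2.2), the inner region contributes $16\pi^2(m-4/r_0)$ in the orientation of the chart. The contribution of the outer region is independent of $m$. Thus
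$$
\int_{T_\pm}\langle F_A\wedge F_A\rangle=\pm16\pi^2m_\pm+(\text{a bounded term independent of }m_\pm).
$$
Outside the tubes the curvature is $\omega n$. Together with (4.3), this proves (4.4). The integer $k_0$ is independent of $\zeta$ by continuity. ∎

## 5. Solving the equation modulo four dimensions

We use the metric of the unit sphere. For $E$-valued forms of degree $0$ or $1$, put
$$
\|u\|_A^2=\|\nabla_Au\|_2^2+3\|u\|_2^2 .
$$

**Lemma 7.** *Every $\Gamma$-invariant $u$ satisfies*
$$
\|u\|_4+\|u/r\|_2+N\|u^\perp\|_2\le C\|u\|_A .\tag{5.1}
$$
*If $u$ has degree $0$, then also $\|u\|_A\le C\|d_Au\|_2$.*

*Proof.* The first two terms in (5.1) are controlled by Kato's inequality, the Sobolev inequality, and Hardy's inequality in codimension three.

Let $\mathcal L_\xi$ be the Lie derivative defined by the circle action on $E_0$ from §4.1. By (4.1), $\mathcal L_\xi-\nabla^{\rm ab}_\xi$ is a zeroth-order operator of size $O(1/r)$. Then (4.2) and Hardy's inequality give $\|\mathcal L_\xi u\|_2\le C\|u\|_A$.

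Regard $n^\perp$ as a complex line bundle, and expand $u^\perp$ in Fourier modes for this circle action. The generator of the rotations in $\Gamma$ acts with an additional phase $m_+\tau$. So only frequencies in $m_++N\mathbb Z$ occur, up to an overall sign. These have absolute value at least $\min(m_+,m_-)\ge\mu_0N$. Hence $\mu_0N\|u^\perp\|_2\le\|\mathcal L_\xi u\|_2$, which proves (5.1).

Now let $u$ have degree $0$, and let $O$ be a fixed ball about the origin disjoint from the tubes. On $O$ the section $n$ is parallel. The function $\langle u,n\rangle$ changes sign under $\sigma$, so it has mean zero on $O$. Apply Poincaré's inequality first to $|u|$ on $S^4$, and then to $\langle u,n\rangle$ on $O$:
$$
\|u\|_2\le C\big(\|d_Au\|_2+\|u\|_{L^2(O)}\big)\le C\big(\|d_Au\|_2+\|u^\perp\|_2\big).
$$
By (5.1), the last term can be absorbed for large $N$. ∎

Let $\mathcal H$ be the Hilbert space of $\Gamma$-invariant $E$-valued $1$-forms of class $W^{1,2}$, with norm $\|\cdot\|_A$. Put $\delta_N=N^{-1/4}\log N$.

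**Lemma 8.** *For $a\in\mathcal H$ we have $\big|\int\langle F_A,d_Aa\rangle\big|\le C\delta_N\|a\|_A$.*

*Proof.* Let $a_\pm=\chi(r/2\rho)\,a$ in $T_\pm$, extended by zero. By Hardy's inequality, $\|a_\pm\|_A\le C\|a\|_A$. The remainder $a-a_+-a_-$ is supported where $A=A^{\rm ab}$ is Yang–Mills, so it contributes nothing. By the Bianchi identity,
$$
\int\langle F_A,d_Aa_\pm\rangle=2\int\langle F_A^\mp,d_Aa_\pm\rangle .
$$
By (4.3), the $L^2$ norm of $F_A^\mp$ on $T_\pm\cap\{r\le4\rho\}$ is $O(\rho^{1/2}|\log\rho|)$. ∎

Let $L\ge1$ be a constant, to be fixed in §6. For $v=(v_+,v_-)$ with $v_\pm\in\operatorname{span}(\partial_{x_1},\partial_{x_2})$, define
$$
Z_v=\chi(Nr/L)\,\iota_{v_\pm}F_A\quad\text{in }T_\pm,
$$
extended by zero. These forms lie in $\mathcal H$. For large $N$ they are supported where $A=M_{m_\pm}$. Let $\mathcal H_0\subset\mathcal H$ consist of the forms that are $L^2$-orthogonal to every $Z_v$.

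**Proposition 9.** *For each $L$ there is $c_L>0$ such that $Q_A(a)\ge c_L\|a\|_A^2$ on $\mathcal H_0$ for all large $N$.*

*Proof.* Otherwise there is a sequence with $N\to\infty$, $a\in\mathcal H_0$, $\|a\|_A=1$ and $\limsup Q_A(a)\le0$. We may assume that $\zeta$ converges and that $m_\pm/N\to\mu_\pm\in(0,1)$. By (1.1),
$$
Q_A(a)=1+2\int\langle F_A,[a\wedge a]\rangle .
$$
The component of $[a\wedge a]$ along $n$ involves only $a^\perp$. So for any fixed $\ell\ge1$, (4.2) and (5.1) give
$$
\begin{aligned}
\int_{r\ge\ell/N}|\langle F_A,[a\wedge a]\rangle|
&\le C\frac{N^2}{\ell^2}\|a^\perp\|_2^2+Ce^{-c\ell}\|a/r\|_2^2\\
&\le C(\ell^{-2}+e^{-c\ell}).
\end{aligned}\tag{5.2}
$$

In each tube, $a$ has period $2\pi/N$ in $\theta$. Pull it back by $(\theta,x)\mapsto(\theta/N,x/N)$ and multiply by $N^{1/2}$. This gives a form on $\{r<Nr_0\}\subset W$. After multiplication by constants, the pulled-back metrics converge smoothly on compact sets to $g_0$. The pulled-back connections converge in the same sense to $M_{\mu_\pm}$.

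The integrals of $|\nabla_Aa|^2$ and $\langle F_A,[a\wedge a]\rangle$ are preserved by this operation, because they are scale invariant and each tube consists of $N$ periods. The bound on $\|a/r\|_2$ is preserved for the same reason. A subsequence therefore converges, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to forms $\tilde a_\pm$ on $W$ with
$$
\tilde a_\pm/r\in L^2,\qquad \sum_\pm\|\nabla_{M_{\mu_\pm}}\tilde a_\pm\|_2^2\le1 .
$$
By (5.2), the curvature term passes to the limit:
$$
1+2\sum_\pm\int_W\langle F_{M_{\mu_\pm}},[\tilde a_\pm\wedge\tilde a_\pm]\rangle\le0 .\tag{5.3}
$$
Hence $\sum_\pm Q_{M_{\mu_\pm}}(\tilde a_\pm)\le0$. By Lemma 3, $\tilde a_\pm=\iota_{v_\pm}F_{M_{\mu_\pm}}$ for some $v_\pm\in\mathbb R^4$.

Invariance under $\sigma$ forces $v_\pm\in\operatorname{span}(\partial_{x_1},\partial_{x_2})$. The orthogonality conditions pass to the limit and give $\int\chi(r/L)|\iota_{v_\pm}F_{M_{\mu_\pm}}|^2=0$. Thus $\tilde a_\pm=0$, contradicting (5.3). ∎

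**Proposition 10.** *For fixed $L$, large $N$ and every $\zeta\in\mathcal P$, there is a smooth $a\in\mathcal H_0$ with $\|a\|_A\le C_L\delta_N$ such that $A'=A+a$ satisfies*
$$
d_{A'}^*F_{A'}+d_Ad_A^*a=Z_v\tag{5.4}
$$
*for some $v$. For fixed $m_\pm$, the form $a$ depends continuously on $\zeta$ in $W^{1,2}$. Moreover,*
$$
\|F_{A'}-F_A\|_2\le C_L\delta_N,\qquad |\mathrm{YM}(A')-\mathrm{YM}(A)|\le C_L\delta_N^2.\tag{5.5}
$$

*Proof.* Consider $\mathcal E(a)=\mathrm{YM}(A+a)+\frac12\|d_A^*a\|_2^2$. It has the expansion
$$
\mathcal E(a)=\mathrm{YM}(A)+\int\langle F_A,d_Aa\rangle+\tfrac12Q_A(a)+\tfrac12\int\langle d_Aa,[a\wedge a]\rangle+\tfrac18\|[a\wedge a]\|_2^2 .
$$
Its gradient on $\mathcal H_0$ has the form $e+\mathcal Ta+\mathcal N(a)$. Lemma 8 gives $\|e\|_A\le C\delta_N$. The operator $\mathcal T$ is uniformly bounded by Hardy's inequality, and $\|\mathcal T^{-1}\|\le c_L^{-1}$ by Proposition 9. The $L^4$ bound in (5.1) gives, on the unit ball,
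$$
\|\mathcal N(a)-\mathcal N(b)\|_A\le C(\|a\|_A+\|b\|_A)\|a-b\|_A .
$$
The contraction principle yields a unique small critical point of $\mathcal E|_{\mathcal H_0}$, and it has norm at most $C_L\delta_N$. The bounds (5.5) follow.

By the Lagrange multiplier rule, (5.4) holds when tested against invariant forms. Averaging over $\Gamma$ shows that it holds against all forms. The bundles $E$ form a smooth equivariant family over $\mathcal P$, so they can be identified with a fixed bundle. The implicit function theorem then gives continuity in $\zeta$.

For regularity, write (5.4) as
$$
(\Delta_A+1)a+a\,\#\,\nabla_Aa+a\,\#\,a\,\#\,a\in L^2,
$$
where $\#$ denotes bilinear operations with smooth coefficients. This first gives $a\in W^{2,4/3}$. Split $a=a_1+a_2$, with $a_1$ smooth and $\|a_2\|_4$ small. The operator
$$
b\mapsto(\Delta_A+1)b+a_2\#\nabla_Ab+a_2\#a\#b
$$
is then an isomorphism $W^{2,p}\to L^p$ for both $p=4/3$ and $p=3/2$. It sends $a$ into $L^2$, so $a\in W^{2,3/2}$. This exponent is subcritical, and bootstrapping gives smoothness. ∎

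## 6. Balancing, and the proof of Theorem 1

For a vector field $X$, let $S_X$ be the endomorphism of $\Lambda^2$ induced, as a derivation, by the trace-free symmetric part of $\nabla X$. It is symmetric and interchanges $\Lambda^+$ and $\Lambda^-$. Call $X$ *admissible* if it is $O(2)$-invariant and $S_X=0$ along $K_\pm$. In that case $|S_X|\le Cr$.

Any values $X(z_\pm)\in\mathbb R^2$ are attained by an admissible field supported in the tubes. Indeed, in tube coordinates take $X=v+Bx$, with $v$ constant and $B:\mathbb R^3\to\mathbb R^4$ linear. By choosing $B$ we can prescribe every entry of $\mathcal L_Xg$ at $x=0$ except the $\theta\theta$ entry. So we can make $\mathcal L_Xg$ a multiple of $g$ there. Now cut off and average over $\sigma$. This construction can be made smooth in $\zeta$.

Define the force
$$
\mathcal F_N(X)=\int\langle d_{A'}^*F_{A'},\iota_XF_{A'}\rangle .
$$

**Lemma 11.** *Let $X$ be admissible and depend smoothly on $\zeta$. As $N\to\infty$, $\mathcal F_N(X)$ converges uniformly in $\zeta$ to*
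$$
\mathcal F(X)=16\pi^2\big(\omega^-(\xi,X)|_{z_+}-\omega^+(\xi,X)|_{z_-}\big),\tag{6.1}
$$
*where $\omega^\pm$ are the self-dual and anti-self-dual parts of $\omega$.*

*Proof.* For $F=F_{A'}$, the Bianchi identity gives
$$
d_{A'}\iota_XF=\nabla_XF+F(\nabla_\cdot X,\cdot)+F(\cdot,\nabla_\cdot X).
$$
Pair this with $F$ and integrate. The skew part of $\nabla X$ contributes nothing, and its trace part cancels the term $\nabla_XF$. Hence
$$
\mathcal F_N(X)=2\int\langle F_{A'}^+,S_XF_{A'}^-\rangle .
$$
Since $\|rF_A\|_2\le C$, (5.5) shows that replacing $A'$ by $A$ changes this by $O(\delta_N)$. For $A$, the integrand is bounded by the integrable function $Cr^{-2}|\log r|$, by (4.2) and (4.3). Also $F_A=\omega n$ for $r\ge2\rho$. So the limit is
$$
2\int_U\langle\omega^+,S_X\omega^-\rangle=2\int_U\omega^+\wedge\mathcal L_X\omega^-=2\int_Ud(\omega^+\wedge\iota_X\omega^-).\tag{6.2}
$$

We evaluate this by Stokes' theorem. For a smooth circle-invariant $1$-form $\eta$ on $W$,
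$$
\int_{\partial\{r\le t\}}\omega_0\wedge\eta\longrightarrow8\pi^2\eta(\partial_\theta)|_{x=0}\qquad(t\to0).
$$
Near $K_+$ we have $\omega^+=\omega_0+O(1/r)$, and $\omega^-$ is smooth. This gives the first term of (6.1). Near $K_-$ use $\omega^+\wedge\iota_X\omega^-=-\omega^-\wedge\iota_X\omega^+$ and $-\omega^-=\omega_0+O(1/r)$. Since this chart reverses orientation, we obtain the second term. ∎

**Lemma 12.** *Let $X_0,\dots,X_3$ be admissible fields, depending smoothly on $\zeta$, whose values at $(z_+,z_-)$ form a basis of $\mathbb R^2\times\mathbb R^2$. One can fix $L$ so that the following holds for all large $N$ and all $\zeta$. If $\mathcal F_N(X_j)=0$ for $j=0,\dots,3$, then $A'$ is Yang–Mills.*

*Proof.* Put $G=d_{A'}^*F_{A'}$, $u=d_A^*a$ and $Z=Z_v$, so that $G=Z-d_Au$ by (5.4). Choose $X$ in the span of the $X_j$ with $X=v_\pm+O(r|v|)$ in $T_\pm$. By hypothesis, $G$ is $L^2$-orthogonal to $\iota_XF_{A'}$. It is also orthogonal to $d_{A'}u$, because $d_{A'}^*G=0$.

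In the following estimates, $c$ and $C$ are independent of $L$, provided $N$ is large in terms of $L$. Integration over $r\le1/N$ gives
$$
\|Z\|_2\ge cN^{1/2}|v| .
$$
By (4.2) and (5.5),
$$
\|\iota_XF_{A'}-Z\|_2\le C\big((N/L)^{1/2}+1\big)|v| .
$$
Next we claim that
$$
\Big|\int\langle Z,d_Au\rangle\Big|\le C\big((N/L)^{1/2}+1\big)|v|\,\|d_Au\|_2 .
$$
To prove this, replace the metric in each tube by the corresponding constant multiple of $g_0$. The error is at most $C\|rZ\|_2\|d_Au\|_2\le C|v|\|d_Au\|_2$. Now integrate by parts. For the flat metric, $\iota_{v_\pm}F_{M_{m_\pm}}$ is coclosed, so only the derivative of the cutoff remains. That term is bounded by $C|v|r^{-3}$ and supported in $L/N\le r\le2L/N$. The claim follows from $\|u/r\|_2\le C\|d_Au\|_2$, which holds by Lemma 7.

Lemma 7 also gives
$$
\|d_{A'}u-d_Au\|_2\le C\|a\|_4\|u\|_4\le C_L\delta_N\|d_Au\|_2 .
$$

We may therefore fix $L$ so that, for large $N$,
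$$
\|\iota_XF_{A'}-Z\|_2\le\tfrac14\|Z\|_2,\qquad
\|d_{A'}u-d_Au\|_2\le\tfrac14\|d_Au\|_2,
$$
$$
\Big|\int\langle Z,d_Au\rangle\Big|\le\tfrac14\|Z\|_2\|d_Au\|_2 .
$$
Put $\Sigma=\|Z\|_2+\|d_Au\|_2$. The last inequality gives $\|G\|_2^2\ge\frac38\Sigma^2$. Since $G$ is orthogonal to $\iota_XF_{A'}-d_{A'}u$, the first two give
$$
\|G\|_2\le\|G-\iota_XF_{A'}+d_{A'}u\|_2\le\tfrac14\Sigma .
$$
Hence $\Sigma=0$ and $G=0$. ∎

**Proof of Theorem 1.** Let $X_0$ be the dilation field $Y(y)=y$. It is conformal on $S^4$, so $S_{X_0}=0$ and $\mathcal F_N(X_0)=0$ identically. For $j=1,2,3$, choose admissible fields $X_j$ with $X_j(z_\pm)=\partial z_\pm/\partial\zeta_j$. These four fields satisfy the hypothesis of Lemma 12. Fix $L$ accordingly.

We have $\omega^\pm=\pm\omega_\pm$. So (3.1) and Lemma 11 give
$$
\mathcal F_N(X_j)\longrightarrow-16\pi^2\frac{\partial}{\partial\zeta_j}V(z_-,z_+),\qquad j=1,2,3,
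$$
uniformly on $\mathcal P$. For large $N$, Proposition 5 shows that each continuous function $\zeta\mapsto\mathcal F_N(X_j)$ has opposite signs on the two corresponding faces of $\mathcal P$. By the Poincaré–Miranda theorem, the three functions have a common zero. At that parameter, $A'$ is Yang–Mills by Lemma 12.

Given $k_\pm$, take $m_+=k_++k_0$, $m_-=k_-$ and $\mu_0=(2+2\Lambda)^{-1}$. Then $c_2(E)=k_--k_+$ by (4.4). The difference $\|F^+\|_2^2-\|F^-\|_2^2$ is the same for $A$ and $A'$. So (4.4) and (5.5) give $\|F_{A'}^\pm\|_2^2=16\pi^2k_\pm+O(1)$. For the last assertion of the theorem, fix $k_--k_+$ and let $k_+\to\infty$. ∎

## 7. The Dirichlet problem

We now prove Theorem 2. Put $\Omega_j=\frac i2dy_j\wedge d\bar y_j$. By circle invariance,
$$
\gamma_0(0)=c_+(\Omega_1+\Omega_2)+c_-(\Omega_1-\Omega_2).
$$
Replacing $(a_0,\mathbf e)$ by $(-a_0,-\mathbf e)$ if necessary, we may assume $2c_+>3|c_-|$.

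### 7.1. The abelian field and its forces

We use the configurations $(sz_+,sz_-)$, with $\zeta\in\mathcal P$ and a small scale $s>0$. Let $\omega_\pm$ be the associated forms. By Hodge theory, there is a unique closed and coclosed $2$-form $\gamma_1$ on $\overline{\mathbb B}$ with $i^*\gamma_1=-i^*(\omega_+-\omega_-)$. It is odd, by uniqueness.

The unscaled forms are smooth at $\infty$. Hence $\omega_\pm=O(s^2)$ near $S^3$ with all derivatives, and elliptic estimates give $\gamma_1=O(s^2)$. Put
$$
\gamma=\varepsilon\gamma_0+\gamma_1,\qquad \omega=\omega_+-\omega_-+\gamma .
$$
This form is closed, coclosed and odd. It has the same singularities as before, and $i^*\omega=\varepsilon\,da_0$.

Choose admissible fields $X_0,\dots,X_3$ supported in the tubes, with
$$
X_0(sz_\pm)=sz_\pm,\qquad X_j(sz_\pm)=s\,\partial z_\pm/\partial\zeta_j\quad(j=1,2,3).
$$
Define $\mathcal F(X_j)$ by (6.1), evaluated at $sz_\pm$. We find a box in $(s,\zeta)$ on whose faces these four forces have the signs needed for the Poincaré–Miranda theorem.

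*The faces coming from $\mathcal P$.* For $j=1,2,3$,
$$
\mathcal F(X_j)=-16\pi^2\partial_{\zeta_j}V+O(s^2),
$$
uniformly for $0\le\varepsilon\le1$. Fix a small $s_2>0$ such that the signs given by Proposition 5 persist for all $s\le s_2$.

*The face $s=s_2$.* First take $\varepsilon=0$. For the dilation field $Y$, the integrand in (6.2) vanishes. Apply Stokes' theorem on $\mathbb B\setminus(K_+\cup K_-)$. The terms at the knots sum to $\mathcal F(X_0)$. Since $i^*\omega=0$, we obtain
$$
\mathcal F(X_0)=-2\int_{S^3}\omega^+\wedge\iota_Y\omega^-=-\frac12\int_{S^3}|\iota_Y\omega|^2 .
$$
This is strictly negative. Otherwise all components of $\omega$ would vanish on $S^3$. Its extension by zero would then be weakly closed and coclosed away from the knots, hence analytic there, and hence zero. This is impossible. By compactness of $\mathcal P$, we still have $\mathcal F(X_0)<0$ at $s=s_2$ for all sufficiently small $\varepsilon>0$. Fix such an $\varepsilon$.

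*The face $s=s_1$.* Since $V$ is dilation invariant, only $\gamma$ contributes to $\mathcal F(X_0)$. As $s\to0$,
$$
\begin{aligned}
\frac{\mathcal F(X_0)}{16\pi^2}
&=\varepsilon s^2\Big(c_+(2z_{-,1}^2+3z_{-,2}^2)-c_-(2z_{+,1}^2-3z_{+,2}^2)\Big)+O(s^3)\\
&\ge\varepsilon s^2(2c_+-3|c_-|)+O(s^3),
\end{aligned}
$$
because $|z_-|>1>|z_+|$. Fix $s_1\in(0,s_2)$ so that $\mathcal F(X_0)>0$ at $s=s_1$.

### 7.2. Gluing with a boundary condition

We repeat §§4–6 with this $\omega$ and the compact parameter box $[s_1,s_2]\times\mathcal P$. By conformal invariance, we may give $\mathbb B$ the metric of a round hemisphere. The connection $i^*A^{\rm ab}$ is abelian with curvature $\varepsilon\,da_0\,n$. Since $S^3$ is simply connected, it is gauge equivalent to $\varepsilon a_0\mathbf e$.

Include the condition $i^*a=0$ in the definition of $\mathcal H$, so that $A+a$ has the required boundary value. The boundary enters the proofs in the following places only.

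1. Formula (1.1) has no boundary term, because $i^*a=0$ and the boundary is totally geodesic.
2. The integration by parts in Lemma 8 has no boundary term, because $i^*a=0$.
3. The critical point in Proposition 10 solves (5.4) with the elliptic relative boundary conditions $i^*a=0$ and $d_A^*a|_{S^3}=0$. The second is the natural boundary condition for $\mathcal E$. The regularity argument uses the $L^p$ theory for these conditions.
4. In Lemma 12, $G$ is still orthogonal to $d_{A'}u$, because $u=d_A^*a$ vanishes on $S^3$.

The fields $X_j$ have compact support, so Lemma 11 holds unchanged. For large $N$, §7.1 and the Poincaré–Miranda theorem give a common zero of the four functions $\mathcal F_N(X_j)$. By Lemma 12, the corresponding connection $A'$ solves the Dirichlet problem.

By the proof of Lemma 6, its relative Chern number is $m_--m_+$ plus a fixed integer. By (4.4) and (5.5), its energy is $8\pi^2N+O(1)$. Fixing $m_--m_+$ arbitrarily and letting $N\to\infty$ proves Theorem 2. ∎
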